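\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\WW{\mathcal{W}}

\begin{document}

\title[Inelastic collisions for the fractional KdV equation]{Far field asymptotics and inelastic collisions\\ for the fractional Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q53; Secondary 35B40, 35C08, 35R11}
\keywords{Fractional KdV equation, solitary waves, inelastic collision, asymptotic profiles, decay estimates.}

\begin{abstract}
The equation $\p_tu=\p_x(|D|^\alpha u-u^2)$ is considered in the whole subcritical range $1/2<\alpha<2$. We prove that, apart from the Benjamin--Ono case $\alpha=1$, two ground state solitary waves never collide elastically. A solution which is a pure two-soliton as $t\to-\infty$, with any two distinct speeds, cannot be a pure multi-soliton as $t\to+\infty$. The proof compares two far field expansions of the same solution.
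\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the collision of solitary waves for the fractional Korteweg--de Vries equation
\begin{equation}\label{eq}
\p_tu=\p_x(D^\alpha u-u^2),\qquad x\in\R,\ t\in\R,
\end{equation}
where $u$ is real and $D^\alpha=(-\p_x^2)^{\alpha/2}$. We assume throughout that $1/2<\alpha<2$, so that the equation is $L^2$-subcritical. For each $c>0$ it has a stable solitary wave $Q_c(x-ct)$, whose profile is the ground state of
\begin{equation}\label{Qeq}
D^\alpha Q_c+cQ_c=Q_c^2 .
\end{equation}

The value $\alpha=1$ gives the Benjamin--Ono equation and the limit value $\alpha=2$ gives the KdV equation. Both are integrable, and their solitons pass through each other leaving no radiation; for $\alpha=1$, see the explicit solutions of Matsuno \cite{Mat} and the soliton resolution theorem of Gassot, G\'erard and Miller \cite{GGM}. For the other values of $\alpha$, Eychenne \cite{E} constructed solutions which behave as a sum of solitary waves in one direction of time. He pointed out that the interactions are not known to be elastic, and presented his result as a first step toward the collision problem for $\alpha\in(1/2,2)$, $\alpha\ne1$. To our knowledge, this problem has not been decided for any such $\alpha$ and any pair of speeds.

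Collisions have been studied for other nonintegrable models. Martel and Merle proved inelasticity for the quartic KdV equation when the ratio of the speeds is small \cite{MM1}, close to one \cite{MM2}, or between $3/4$ and $1$ \cite{MM3}; see also \cite{MMM,Mu}. The work closest to ours in spirit is \cite{MM4}, on the five-dimensional critical wave equation. There the solitons decay algebraically, and a dispersive tail is found in the space asymptotics of an approximate solution. That tail is then followed in time using the finite speed of propagation, which is not available for \eqref{eq}.

The solitary waves of \eqref{eq} also decay algebraically. Indeed, $Q_c=K_c*Q_c^2$, where $K_c$ is the kernel of $(c+D^\alpha)^{-1}$. Rotating the contour in the Fourier integral gives the classical formula
$$K_c(x)=\frac1\pi\int_0^\infty\frac{s^\alpha\sin(\pi\alpha/2)\,e^{-s|x|}}{c^2+2cs^\alpha\cos(\pi\alpha/2)+s^{2\alpha}}\,ds .$$
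Thus $K_c\in L^1$ and, as $|x|\to\infty$, we have $K_c^{(n)}(x)=O(|x|^{-1-\alpha-n})$ and
\begin{equation}\label{K}
K_c(x)=\frac{\kappa}{c^2}|x|^{-1-\alpha}+C|x|^{-1-2\alpha}+O(|x|^{-1-3\alpha}),\qquad
\kappa=\frac{\Gamma(1+\alpha)}{\pi}\sin\frac{\pi\alpha}2 .
\end{equation}

For the dissipative counterpart of \eqref{eq}, Brandolese and Karch \cite{BK} showed how the algebraic tail of a kernel passes to the solutions of the nonlinear problem. They replace the source in the Duhamel formula by a point mass and control the error by weighted space-time estimates. The coefficient of the far field is then a space-time integral of the nonlinearity. Our aim is to use this idea to settle the two-soliton collision problem for \eqref{eq}. Section~\ref{main} contains the statements. The space-time estimates are proved in Section~\ref{est}, and the far field is computed in Section~\ref{prof}.

{\bf Notation.}
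We write $\|\cdot\|_p$ for the $L^p$-norm, $\|\cdot\|$ for the $H^{\alpha/2}$-norm, $\la\cdot,\cdot\ra$ for the duality in $x$, and $\la x\ra=(1+x^2)^{1/2}$. We put $\p=\p_x$, and a dot denotes a time derivative. The Fourier transform is $\widehat f(\xi)=\int fe^{-ix\xi}dx$, and $\omega(\xi)=\xi|\xi|^\alpha$. Constants denoted by $C$ may change at each occurrence; inside an expansion they may have either sign. We fix a number $\delta$ with $0<\delta<\min\{\alpha-\frac12,\frac12\}$.

\section{Main results}\label{main}

By a \emph{solution} on an interval $I$ we mean a function $u\in C(I,H^{\alpha/2})$ which, on each compact subinterval, is a uniform limit in $H^{\alpha/2}$ of $H^\infty$ solutions of \eqref{eq}. It conserves
$$M[u]=\int u^2,\qquad E[u]=\frac12\int|D^{\alpha/2}u|^2-\frac13\int u^3 .$$
If $\alpha>6/7$, every datum in $H^{\alpha/2}$ generates such a solution on $\R$, see \cite{HIKK,MPV}. If $u$ is a solution, so are its \emph{reflection} $u(-x,-t)$ and its rescalings $\lambda u(\lambda^{1/\alpha}x,\lambda^{1+1/\alpha}t)$.

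We use the following facts from Frank and Lenzmann \cite{FL}. The ground state $Q_c(x)=cQ_1(c^{1/\alpha}x)$ is even, positive, and bounded by $C\la x\ra^{-1-\alpha}$. The operator $L_c=D^\alpha+c-2Q_c$ has essential spectrum $[c,\infty)$, exactly one negative eigenvalue, which is simple, and kernel spanned by $Q_c'$. Equation \eqref{Qeq} implies $Q_c\in H^\infty$. With $\beta=2-1/\alpha>0$, we have
$$m(c)\equiv\int Q_c=c^{\beta-1}m(1),\quad M(c)\equiv\int Q_c^2=c\,m(c),\quad E[Q_c]=c^{\beta+1}E[Q_1].$$
Here $E[Q_1]\neq0$, because $\p_cE[Q_c]=-cM'(c)/2$. The function $\Lambda Q_c=\p_cQ_c$ satisfies $L_c\Lambda Q_c=-Q_c$ and $\la\Lambda Q_c,Q_c\ra>0$. Hence Weinstein's criterion \cite{W} gives
\begin{equation}\label{coer}
\|f\|^2\le C\la L_cf,f\ra+C'\bigl(\la f,Q_c\ra^2+\la f,Q_c'\ra^2\bigr)
\end{equation}
with positive constants $C$ and $C'$.

A solution is a \emph{pure $N$-soliton as $t\to+\infty$}, with speeds $c_1,\dots,c_N>0$, if
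$$\Bigl\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-\rho_j(t))\Bigr\|\to0\qquad\text{as }t\to+\infty,$$
for some functions such that $\rho_j(t)/t\to c_j$ and $|\rho_j(t)-\rho_k(t)|\to\infty$ for $j\ne k$. The definition as $t\to-\infty$ is the same. No rate of convergence and no spatial decay are required.

\begin{theorem}\label{th1}
Let $\alpha\in(1/2,2)$, $\alpha\ne1$, and $0<c_1<c_2$. Let $u$ be a solution of \eqref{eq} on $\R$ which is a pure two-soliton as $t\to-\infty$, with speeds $c_1,c_2$. Then there is no $N\ge1$ such that $u$ is a pure $N$-soliton as $t\to+\infty$.
\end{theorem}

\begin{remark}
For $\alpha>6/7$, solutions satisfying the hypothesis exist for all $c_1<c_2$, by \cite{E} and reflection. For smaller $\alpha$, the construction in \cite{E} assumes well-posedness in the energy space. Our proof does not use that assumption.
\end{remark}

\begin{remark}
In particular, the two waves cannot recover their original sizes, even locally. Suppose that $u(\cdot+\rho_j(t),t)\rightharpoonup Q_{c_j}$ in $L^2$ as $t\to+\infty$, with $\rho_j(t)/t\to c_j$ for $j=1,2$. The conservation of $M$ forces the remainder to vanish in $L^2$. The conservation of $E$ then forces it to vanish in $H^{\alpha/2}$, contrary to Theorem~\ref{th1}.
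\end{remark}

On the way, we find the exact rate at which a two-soliton decouples. The solutions of \cite{E} were known to have a remainder $O(t^{-\alpha/2})$ and positions $c_jt+O(t^{1-\alpha/4})$. It was left open there whether the trajectories are asymptotic to straight lines.

\begin{theorem}\label{th2}
Let $\alpha\in(1/2,2)$, and let $u$ be a pure two-soliton as $t\to+\infty$ with speeds $c_1<c_2$. There are $x_1,x_2\in\R$ and $C^1$ functions $y_j(t)=c_jt+x_j+O(t^{-\alpha})$ such that, for large $t$,
$$C^{-1}t^{-1-\alpha}\le\bigl\|u(t)-Q_{c_1}(\cdot-y_1(t))-Q_{c_2}(\cdot-y_2(t))\bigr\|\le Ct^{-1-\alpha}.$$
\end{theorem}

Let us outline the proof of Theorem~\ref{th1}. If $u$ is pure at both ends, conservation laws show that the outgoing speeds are again $c_1$ and $c_2$. The only unknown effects of the collision are then the two shifts $\Delta_1,\Delta_2$ of the trajectories. The difference $\e$ between $u$ and the two waves solves an equation $\p_t\e=\p(D^\alpha\e-S)$ and vanishes as $t\to\pm\infty$. It is therefore given by two Duhamel formulas,
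\begin{equation}\label{duh}
\e(0)=-\int_{-\infty}^0\p e^{-t\p D^\alpha}S(t)\,dt=\int_0^{\infty}\p e^{-t\p D^\alpha}S(t)\,dt .
\end{equation}
As in \cite{BK}, we replace $S$ by point masses, which here travel with the waves. The first moments of the two expressions, and their far fields of orders $|x|^{-2-\alpha}$ and $|x|^{-3-\alpha}$, must agree. We carry out this comparison on the Fourier side, as $\xi\to0$. It gives three linear equations for $\Delta_1$ and $\Delta_2$, which are incompatible.

\section{Preliminary space-time estimates}\label{est}

We start with the tails of the solitary waves. Expansions of this kind are known, see \cite{BL,EV}; we include a short proof of the version we need.

\begin{lemma}\label{tail}
For all $n\ge0$, $|\p^nQ_c|+|\p^n\Lambda Q_c|\le C\la x\ra^{-1-\alpha-n}$. Moreover, with $m=m(c)$,
\begin{align}
Q_c(x)&=\frac{\kappa m}c|x|^{-1-\alpha}+C|x|^{-1-2\alpha}+o(|x|^{-2-\alpha}),&&|x|\to\infty,\label{Qx}\\
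\widehat Q_c(\xi)&=m-\frac mc|\xi|^\alpha+C|\xi|^{2\alpha}+C\xi^2+o(|\xi|^{1+\alpha}),&&\xi\to0.\label{Qxi}
\end{align}
\end{lemma}

\begin{proof}
Let $s_n(r)=\sup_{|x|\ge r}|\p^nQ_c|$, and assume the bound for derivatives of order less than $n$. In $K_c*Q_c^2$, split $Q_c^2$ by a cut-off equal to $1$ on $|y|\le r/4$ and supported in $|y|\le r/2$. In the inner part let the derivatives fall on $K_c$. This gives $s_n(r)\le Cr^{-1-\alpha-n}+Cr^{-1-\alpha}s_n(r/4)$, and finitely many iterations yield the bound on $\p^nQ_c$. The other bound follows from $c\Lambda Q_c=Q_c+xQ_c'/\alpha$.

Next, $Q_c(x)-M(c)K_c(x)=\int[K_c(x-y)-K_c(x)]Q_c^2(y)\,dy$. The region $|y|\le|x|/2$ contributes $O(|x|^{-3-\alpha})$, by the Taylor formula and evenness. Its complement contributes $O(|x|^{-2-2\alpha})$. Since $3\alpha>1+\alpha$, \eqref{Qx} follows from \eqref{K}. Finally, $\widehat Q_c=\widehat{Q_c^2}/(c+|\xi|^\alpha)$, and the even function $Q_c^2$ has moments of every order less than $1+2\alpha$. This gives \eqref{Qxi}.
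\end{proof}

The next lemma is an elementary variant, for slowly varying weights, of commutator estimates from \cite{KMR,E}.

\begin{lemma}\label{comm}
Let $Y\ge1$, $a(x)=a_0(\frac{x-x_0}Y)$ and $w(x)=Y^{-1}\theta_0(\frac{x-x_0}Y)^2$, where $a_0',\theta_0\in C_c^\infty(\R)$. Put $D_a=\frac12(aD^\alpha+D^\alpha a)$. Then, uniformly in $x_0$, $Y$ and $f\in H^\infty$,
\begin{align}
\la af,\p D^\alpha f\ra&=-\tfrac{1+\alpha}2\textstyle\int a'|D^{\alpha/2}f|^2+O(Y^{-1-\alpha}\|f\|_2^2),\label{c1}\\
\la D_af,\p D^\alpha f\ra&=-\tfrac{1+\alpha}2\textstyle\int a'|D^{\alpha}f|^2+O(Y^{-1-\alpha}\|f\|^2),\label{c2}\\
\la a'f,D^\alpha f\ra&=\textstyle\int a'|D^{\alpha/2}f|^2+O(Y^{-1-\alpha}\|f\|_2^2),\label{c3}\\
\|\p[D^\alpha,a]f-\alpha a'D^\alpha f\|_2&\le CY^{-3/2}\|f\|.\label{c4}
\end{align}
Furthermore,
\begin{align}
\textstyle\int w|f|^3&\le C\|f\|_2\Bigl(\textstyle\int w(f^2+|D^{\alpha/2}f|^2)+Y^{-1-\alpha}\|f\|_2^2\Bigr),\label{c5}\\
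\textstyle\int wf^4&\le C\|f\|_2^2\Bigl(\textstyle\int w(f^2+|D^{\alpha}f|^2)+Y^{-2}\|f\|^2\Bigr).\label{c6}
\end{align}
\end{lemma}

\begin{proof}
Write $k=\xi-\eta$, and note that $\int|k|^s|\widehat{a'}(k)|\,dk=CY^{-1-s}$. We have $\la af,\p D^sf\ra=-\frac12\la[\p D^s,a]f,f\ra$. In Fourier variables, this commutator has the kernel $\widehat{a'}(k)d_s(\xi,\eta)/2\pi$, where $d_s=(\xi|\xi|^s-\eta|\eta|^s)/k$. The function $d_s-(1+s)|\xi\eta|^{s/2}$ is symmetric and vanishes on the diagonal. Hence it is $O(k^2|\eta|^{s-2})$ if $|k|\le|\eta|/2$, and it is $O(|k|^s)$ otherwise. For $s=\alpha$ it is thus $O(|k|^\alpha)$, and the Young inequality gives \eqref{c1}. For $s=2\alpha$ it is $O(|k|^\alpha|\xi\eta|^{\alpha/2}+|k|^{2\alpha})$. This gives \eqref{c2}, because
$$\la D_af,\p D^\alpha f\ra=-\tfrac14\textstyle\int a'|D^\alpha f|^2+\tfrac12\la af,\p D^{2\alpha}f\ra .$$
In the same way, \eqref{c3} follows from $(|\xi|^{\alpha/2}-|\eta|^{\alpha/2})^2\le|k|^\alpha$, and \eqref{c4} follows from
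$$\Bigl|\frac{\xi(|\xi|^\alpha-|\eta|^\alpha)}k-\alpha|\eta|^\alpha\Bigr|+\bigl||\xi|^\alpha-|\eta|^\alpha\bigr|\le C\bigl(|k|^\alpha+|k|\la\eta\ra^{\alpha/2}\bigr).$$
With $\theta=\theta_0(\frac{x-x_0}Y)$, these two inequalities also give $\|[D^{\alpha/2},\theta]f\|_2\le CY^{-\alpha/2}\|f\|_2$ and $\|[D^\alpha,\theta]f\|_2\le CY^{-1/2}\|f\|$. To obtain \eqref{c5} and \eqref{c6}, apply to $\theta f$ the embeddings $H^{\alpha/2}\subset L^4$ and $H^\alpha\subset L^\infty$.
\end{proof}

Fix a function $\chi_0$ with $\chi_0=0$ on $(-\infty,0]$, $\chi_0=1$ on $[1,\infty)$, and $\chi_0'=\theta_0^2$ for some $\theta_0\in C_c^\infty(0,1)$.

\begin{lemma}\label{mono}
Let $Y\geq1$ and $\chi(x)=\chi_0(\frac{x-x_0}Y)$. If $n=\|f\|_{L^2(x>x_0-Y)}$ is small enough, then
$$\la\chi f,\p(D^\alpha f-f^2)\ra\le Cn\int\chi'f^2+CY^{-1-\alpha}n\|f\|_2 .$$
\end{lemma}

\begin{proof}
Let $\tilde f$ be the product of $f$ with a cut-off vanishing for $x\le x_0-Y$ and equal to $1$ for $x\ge x_0-Y/2$. Away from the origin, the kernel of $\p D^\alpha$ is $O(|x|^{-2-\alpha})$. So replacing $f$ by $\tilde f$ on the left costs $O(Y^{-1-\alpha}n\|f\|_2)$. The cubic term equals $\frac23\int\chi'\tilde f^3$. It remains to apply \eqref{c1} and \eqref{c5} to $\tilde f$.
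\end{proof}

All the differential inequalities below are computed for smooth solutions and used after integration in time. In that form they pass to the limit in the definition of a solution. The only term which is not continuous on $H^{\alpha/2}$ is $\int w|D^\alpha\e|^2$ in \eqref{dW}, and for it lower semicontinuity suffices.

\begin{proposition}\label{speeds}
Let $u$ be a pure two-soliton as $t\to-\infty$, with speeds $c_1<c_2$, and a pure $N$-soliton as $t\to+\infty$. Then $N=2$ and the outgoing speeds are $c_1,c_2$.
\end{proposition}

\begin{proof}
First let $u$ be any pure multi-soliton as $t\to-\infty$, with speeds $d_i$. Take $\lambda,d>0$ with $\lambda+2d<\min d_i$. Apply Lemma~\ref{mono} with $x_0=(\lambda+d)t$ and $Y=d|t|$. Since $\p_t\chi=-(x/t)\chi'\le-\lambda\chi'$, integration from $-\infty$ gives, for large negative $t$,
$$\|u(t)\|^2_{L^2(x>\lambda t)}\le C\int_{-\infty}^t|s|^{-1-\alpha}\|u(s)\|_{L^2(x>(\lambda+2d)s)}\,ds .$$
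Thus, if $\|u(t)\|_{L^2(x>\lambda t)}=O(|t|^{-e})$ for all $\lambda\in(0,\min d_i)$, the same holds with $(e+\alpha)/2$ in place of $e$. Starting from $e=0$, we reach some $e>1/2$.

Let $\varphi\in C_c^\infty(-\lambda,\lambda)$, $\varphi(0)=1$, and $\varphi_X=\varphi(\cdot/X)$. Then $\la u(-X),\varphi_X\ra\to0$ as $X\to\infty$. Moreover $\frac d{dt}\la u,\varphi_X\ra=\la u^2,\p\varphi_X\ra+O(X^{-1/2-\alpha})$. By dominated convergence,
$$\lim_{X\to\infty}\la u(0),\varphi_X\ra=\sum_iM(d_i)\int_{-1}^0\varphi'(d_is)\,ds=\sum_im(d_i).$$

Now take $u$ as in the statement, and call $d_i$ its outgoing speeds. Apply the last formula to $u$ and to its reflection, with $\varphi$ even. Together with the conservation of $M$ and $E$, it yields
$$\sum_id_i^s=c_1^s+c_2^s\qquad\text{for }s=\beta-1,\ \beta,\ \beta+1 .$$
No $d_i$ belongs to $(c_1,c_2)$. Otherwise, with $r=1+1/\beta$, strict convexity would give
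$$\sum_ld_l^{\beta+1}\le(d_i^\beta)^r+(c_1^\beta+c_2^\beta-d_i^\beta)^r<c_1^{\beta+1}+c_2^{\beta+1}.$$
Since $\sum_id_i^{\beta-1}(d_i-c_1)(d_i-c_2)=0$, every $d_i$ equals $c_1$ or $c_2$. The identities for $s=\beta$ and $s=\beta+1$ show that each value occurs once.
\end{proof}

We now consider a pure two-soliton as $t\to+\infty$. By scaling, we assume for the rest of the paper that
$$c_2-c_1=1 .$$
We write $m_j=m(c_j)$ and $M_j=M(c_j)$. As an index, $k$ always stands for $3-j$. The usual modulation argument (see \cite[Sect.~2]{E}) gives, for $t\ge t_0$ with $t_0$ large, $C^1$ functions $y_j(t)\sim c_jt$ such that
$$R_j=Q_{c_j}(\cdot-y_j),\qquad R=R_1+R_2,\qquad\e=u-R$$
satisfy $\|\e(t)\|\to0$ and $\la\e,\p R_j\ra=0$. We set
$$p_j=\la\e,R_j\ra,\quad h_j=R_k(y_j),\quad v_j=\dot y_j-c_j-2h_j,\quad F=2(R_1R_2-h_1R_1-h_2R_2).$$
Then $\p_t\e=\p(D^\alpha\e-S)$, where
\begin{equation}\label{S}
S=2R\e+\e^2+2R_1R_2-\sum_j(\dot y_j-c_j)R_j=2R\e+\e^2+F-\sum_jv_jR_j .
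\end{equation}

Let $\Omega_j$ be the half-line of points closer to $y_j$ than to $y_k$. On $\Omega_j$ we write $F=2R_j(R_k-h_j)-2h_kR_k$ and expand $R_k$ at $y_j$. Lemma~\ref{tail} gives $|\p^nF|\le Ct^{-2-\alpha}\la x-y_j\ra^{-\alpha}$ there. The remainder of the first order expansion of $R_k$ is $O(t^{-5/2-\alpha}|x-y_j|^{3/2})$. Hence
\begin{equation}\label{F}
\|F\|_{H^3}\le Ct^{-2-\alpha},\qquad F=2\p R_k(y_j)(x-y_j)R_j+O(t^{-5/2-\alpha})\ \text{ on }\Omega_j .
\end{equation}
Differentiating the orthogonality conditions, we find
\begin{equation}\label{v}
|v_1|+|v_2|\le C(\|\e\|+t^{-2-\alpha}).
\end{equation}

\begin{proposition}\label{rate}
For $t\ge t_0$,
\begin{gather}
\|\e\|+|v_j|+|\dot y_j-c_j|\le Ct^{-1-\alpha},\label{r1}\\
p_j=-(-1)^jM_jh_j+O(t^{-5/2-\alpha}).\label{r2}
\end{gather}
\end{proposition}

\begin{proof}
We use a localized energy of the type introduced in \cite{MMT,Ma} and adapted to \eqref{eq} in \cite{E}. Let $\chi_2=\chi_0(3x/t-3c_1-1)$, $\chi_1=1-\chi_2$, $w=\p\chi_2$, and
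$$a=\sum_jc_j^{-2}\chi_j,\qquad b=\sum_jc_j^{-1}\chi_j .$$
Then $a'$ and $b'$ are negative multiples of $w$, while $\dot a=-(x/t)a'$ and $\dot b=-(x/t)b'$. Lemma~\ref{comm} applies with $Y=t/3$. Define
\begin{gather*}
\WW=\tfrac12\la D_a\e,\e\ra+\int\bigl(\tfrac12b\e^2-aR\e^2-\tfrac13a\e^3\bigr),\qquad
\EE=t^{-3/2}\|\e\|^2+t^{-2-\alpha}\|\e\|,\\
\DD_0=\int w(\e^2+|D^{\alpha/2}\e|^2),\qquad\DD=\DD_0+\int w|D^\alpha\e|^2 .
\end{gather*}
We claim that, for large $t$,
\begin{gather}
\WW\ge C^{-1}\|\e\|^2-C(p_1^2+p_2^2),\label{W}\\
\dot\WW\ge C^{-1}\DD-C\EE,\label{dW}\\
\Bigl|\frac d{dt}\Bigl(p_j+\frac12\int\chi_j\e^2+(-1)^jM_jh_j\Bigr)\Bigr|\le C(\DD_0+\EE+t^{-7/2-\alpha}).\label{dP}
\end{gather}

The functions $\phi_j=\sqrt{\chi_j}$ have Lipschitz constants $O(1/t)$. The quadratic form $\|D^{\alpha/2}(\phi_j\e)\|_2^2-\la\chi_j\e,D^\alpha\e\ra$ has the kernel $C(\phi_j(x)-\phi_j(y))^2|x-y|^{-1-\alpha}$, so it is $O(t^{-\alpha}\|\e\|_2^2)$. Consequently $\|\e\|^2\le C\sum_j\|\phi_j\e\|^2$, and
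$$2\WW=\sum_jc_j^{-2}\la(D^\alpha+c_j-2R_j)\phi_j\e,\phi_j\e\ra+o(1)\|\e\|^2 .$$
Now \eqref{W} follows from \eqref{coer} and the orthogonality conditions.

To prove \eqref{dW}, put $\mu=D^\alpha\e-\e^2$ and $G=D_a\e+b\e-a\e^2=a\mu+b\e+\frac12[D^\alpha,a]\e$. Then $\dot\WW=I_1+I_2+I_3$, with
\begin{align*}
I_1&=\int\dot a\bigl(\tfrac12\e D^\alpha\e-\tfrac13\e^3\bigr)+\tfrac12\int\dot b\e^2+\la G,\p\mu\ra,\\
I_2&=-\int\p_t(aR)\e^2-2\la G,\p(R\e)\ra-2\la aR\e,\p\mu-2\p(R\e)\ra,\\
I_3&=\Bigl\la G-2aR\e,\ \sum_jv_j\p R_j-\p F\Bigr\ra .
\end{align*}
Integration by parts gives
$$\la G,\p\mu\ra=\la D_a\e+b\e,\p D^\alpha\e\ra+\tfrac12\la\p[D^\alpha,a]\e,\e^2\ra+\int\bigl(a'\e^2D^\alpha\e-\tfrac12a'\e^4+\tfrac23b'\e^3\bigr).$$
By \eqref{c1}--\eqref{c3} and the signs of $a',b',\dot a,\dot b$, the quadratic part of $I_1$ is at least $C^{-1}\DD-C\EE$. By \eqref{c4} and \eqref{c6}, its other terms are $O(\|\e\|\DD+\EE)$. Next,
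$$I_2=-\int(a\dot R+b\p R)\e^2+\int(b'-\dot a)R\e^2+2\int a'R\e(\mu-R\e)+\la\p[D^\alpha,a]\e,R\e\ra .$$
We have $R=O(t^{-1-\alpha})$ on the support of $w$, and $\dot R=-\sum_j\dot y_j\p R_j$. Using \eqref{c4} and \eqref{c6} again, we get
$$I_2=\sum_jc_j^{-2}v_j\la\p R_j,\e^2\ra+o(1)\DD+O(\EE).$$
Finally, $L_cQ_c'=0$ and Lemma~\ref{tail} imply $\|(D_a+b-2aR)\p R_j\|_2\le Ct^{-1-\alpha}$. With \eqref{F} and \eqref{v}, this gives
$$I_3=-\sum_jc_j^{-2}v_j\la\p R_j,\e^2\ra+O(\EE).$$
The two sums cancel, and \eqref{dW} follows.

For \eqref{dP}, the first form of \eqref{S}, the identity $L_cQ_c'=0$ and the orthogonality yield
$$\dot p_j=2\la\e,(R_k-h_j)\p R_j\ra+\la\e^2,\p R_j\ra-(\dot y_k-c_k)\la R_k,\p R_j\ra+\la R_k,\p(R_j^2)\ra .$$
The first term is $O(t^{-2-\alpha}\|\e\|)$. In the last two brackets we integrate by parts on $\Omega_j$ only. We find $\la R_k,\p R_j\ra=O(t^{-2-\alpha})$. Expanding $\p R_k$ at $y_j$ and using the evenness of $Q_c$, we also find
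$$\la R_k,\p(R_j^2)\ra=-M_j\p R_k(y_j)+O(t^{-4-\alpha}+t^{-3-2\alpha}).$$
On the other hand, \eqref{c1}, \eqref{c5}, \eqref{F}, \eqref{v} and the orthogonality give
$$\frac12\frac d{dt}\int\chi_j\e^2=-\la\e^2,\p R_j\ra+O(\DD_0+\EE).$$
Since $\dot h_j=(\dot y_j-\dot y_k)\p R_k(y_j)=(-1)^j\p R_k(y_j)+O(\EE+t^{-3-2\alpha})$, we obtain \eqref{dP}.

As $\WW\to0$, inequality \eqref{dW} shows that $\DD$ is integrable. Thus
$$n(t)^2\equiv\sup_{s\ge t}\|\e(s)\|^2+\int_t^\infty\DD\,ds\longrightarrow0 .$$
Integrating \eqref{dP} up to $+\infty$, we get $|p_j|\le C(t^{-1-\alpha}+n^2)$. Integrating \eqref{dW} and using \eqref{W}, we get
$$n^2\le C\bigl(t^{-1/2}n^2+t^{-1-\alpha}n+t^{-2-2\alpha}+n^4\bigr).$$
Hence $n\le Ct^{-1-\alpha}$, which proves \eqref{r1}. Inserting this bound in the integral of \eqref{dP} gives \eqref{r2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The upper bound and the behavior of $y_j$ follow from \eqref{r1}. The lower bound follows from \eqref{r2}, \eqref{Qx} and $|p_j|\le C\|\e\|$.
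\end{proof}

Suppose now that $u$ is a pure two-soliton at both ends, with the same speeds. We define $y_j$ for $t\le-t_0$ by reflection, and join the two parts in any $C^1$ way. The quantities $R_j,\e,p_j,h_j,v_j$ are then defined on $\R$, and \eqref{S} holds for all $t$. Moreover,
\begin{equation}\label{glob}
\|\e\|_2+|\dot y_j-c_j|\le C\la t\ra^{-1-\alpha},\qquad y_j(t)-c_jt\to x_j^\pm\quad\text{as }t\to\pm\infty .
\end{equation}
As in \cite{MM3}, purity at both ends forces decay in space.

\begin{proposition}\label{decay}
In this situation, for $0\le s<1+\alpha$ and $t\in\R$,
\begin{equation}\label{wt}
\|(\la t\ra+|x|)^s\e(t)\|_2\le C\la t\ra^{s-1-\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
Let $n(Y)=\sup_t\|\e(t)\|_{L^2(x>Y)}$. The orbit of $\e$ is relatively compact in $L^2$, so $n(Y)\to0$ as $Y\to\infty$. Fix $d\in(0,1)$ such that $|y_j(t)|\le Y/2$ for $|t|\le dY$ and large $Y$. For these $t$, put $\chi=\chi_0((x-3Y-t)/Y)$. Then $\p_t\chi=-\chi'$, and $|\p^iR_j|\le Cx^{-1-\alpha-i}$ on the support of $\chi$. Lemma~\ref{mono}, the first form of \eqref{S}, and \eqref{glob} give
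$$\frac d{dt}\int\chi\e^2\le CY^{-1-\alpha}\la t\ra^{-1-\alpha}n(Y).$$
We integrate from $-dY$, and we use \eqref{glob} when $|t|\ge dY$. The result is
$$n(5Y)^2\le CY^{-2-2\alpha}+CY^{-1-\alpha}n(Y).$$
So $\nu(Y)=Y^{1+\alpha}n(Y)$ satisfies $\nu(5Y)^2\le C(1+\nu(Y))$, and is therefore bounded. Reflection gives the same bound on the left. Thus $\|\e(t)\|_{L^2(|x|>Y)}\le C(\la t\ra+Y)^{-1-\alpha}$, and \eqref{wt} follows by dyadic summation.
\end{proof}

\section{Asymptotic profiles}\label{prof}

The point mass which replaces $S$ near $y_j$ will be
$$q_j=2p_j-m_jv_j .$$
We first expand it, in an averaged sense, for a pure two-soliton as $t\to+\infty$. In the next three lemmas, time integrals are over $[t_0,\infty)$, the parameter $T$ tends to infinity, and $g_T=g(\cdot/T)$. In the proofs we omit the index $c_j$, and functions of $z$ are evaluated at $z=x-y_j(t)$.

\begin{lemma}\label{odd}
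If $V\in L^2$ is odd and $g\in C_c^\infty(0,\infty)$, then
$$\int\la\e,V(\cdot-y_j)\ra\,g_T(y_j)\,dt=o(T^{-\alpha}).$$
\end{lemma}

\begin{proof}
The integral is $O(T^{-\alpha}\|V\|_2)$ by \eqref{r1}, and it vanishes for $V=Q'$. The operator $L$ maps the odd functions of $H^\alpha$ onto the odd functions of $L^2$ orthogonal to $Q'$. By density, we may therefore take $V=L\zeta'$ with $\zeta=\zeta(z)\in C_c^\infty$ even. As $\la Q,\zeta'\ra=0$, relations \eqref{S}, \eqref{F} and \eqref{r1} give
$$\frac d{dt}\la\e,\zeta\ra=-\la\e,V\ra+O(t^{-2-\alpha}).$$
An integration by parts in $t$ bounds the integral by $CT^{-1-\alpha}$.
\end{proof}

Let us introduce the constants
\begin{gather*}
\tau=\frac{\beta-1}\beta=\frac{\alpha-1}{2\alpha-1},\qquad\ell_j=\frac{\tau m_j}{c_j},\qquad\bar x=c_2x_1-c_1x_2,\\
A_0=-2\tau\kappa\frac{m_1m_2}{c_1c_2},\qquad A_j=(-1)^jc_j^{2+\alpha}A_0 .
\end{gather*}
Note that $\bar x$ is the position at which the lines $x=c_jt+x_j$ meet.

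\begin{lemma}\label{source}
There are constants $A_j'$ such that, for every $g\in C_c^\infty(0,\infty)$,
$$\int q_jg_T(y_j)\,dt=\int_0^\infty\bigl(A_jx^{-1-\alpha}+A_j'x^{-1-2\alpha}+(1+\alpha)B_jx^{-2-\alpha}\bigr)g_T\,dx+o(T^{-1-\alpha}),$$
where $B_1=A_1(\bar x+\ell_1)$ and $B_2=A_2(\bar x+\ell_2)+2A_1\ell_2$.
\end{lemma}

\begin{proof}
We test the equation against a primitive of $\Lambda Q$, a device which goes back to \cite{BSS}. Let $\psi(z)=\int_z^\infty\Lambda Q$ and $m'=m'(c_j)$. Then $\psi(-\infty)=m'$, the function $2\psi-m'$ is odd, and $\psi(z)=O(z^{-\alpha})$ as $z\to+\infty$. The function $D^\alpha\psi$ is odd, and it lies in $L^2$ because $\alpha>1/2$. Put $\zeta(x,t)=\psi(z)g_T(x)$.

We first show that, uniformly in $t$,
\begin{equation}\label{leib}
\|\p D^\alpha\zeta+g_TD^\alpha\Lambda Q-(1+\alpha)g_T'D^\alpha\psi\|_2\le CT^{-1-\delta}.
\end{equation}
The function on the left equals
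$$\psi\,\p D^\alpha g_T+\frac i{2\pi}\int\widehat{g_T}(\xi)e^{i\xi x}\,\varpi_\xi(-i\p)\psi\,d\xi,$$
where $\varpi_\xi(\eta)=\omega(\eta+\xi)-\omega(\eta)-\xi\omega'(\eta)-\omega(\xi)$. The first term is $O(T^{-1/2-\alpha})$ in $L^2$. We have $|\varpi_\xi(\eta)|\le C(|\eta||\xi|^\alpha+|\xi||\eta|^\alpha)$ if $|\eta|\le2|\xi|$, and $|\varpi_\xi(\eta)|\le C(\xi^2|\eta|^{\alpha-1}+|\xi|^{1+\alpha})$ otherwise. Therefore
$$\|\varpi_\xi(-i\p)\psi\|_2\le C\|\varpi_\xi\widehat{\Lambda Q}/\eta\|_2\le C(|\xi|^{1+\delta}+|\xi|^{1/2+\alpha}),$$
and the Minkowski inequality gives \eqref{leib}. To justify these manipulations, apply them to $\psi-\psi(\cdot+n)\in L^2$ and let $n\to+\infty$, using the Fatou lemma.

Fix $d>0$ so small that $y_2(t)\le\frac12T\min(\operatorname{supp}g)$ for $t_0\le t\le dT$. At $t=dT$ we have $\la\e,\zeta\ra=O(T^{-1/2-2\alpha})=o(T^{-1-\alpha})$. Also $\la\e,\zeta\ra\to0$ as $t\to\infty$. By \eqref{S},
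\begin{equation}\label{dz}
\begin{split}
\frac d{dt}\la\e,\zeta\ra={}&\la\e,\ \dot y_jg_T\Lambda Q-(D^\alpha-2R_j)\p\zeta\ra-v_j\la R_j,\p\zeta\ra\\
&+\la(2\e-v_k)R_k,\p\zeta\ra+\la\e^2+F,\p\zeta\ra,
\end{split}
\end{equation}
where $\p\zeta=-g_T\Lambda Q+g_T'\psi$. We evaluate these four terms for $t\ge dT$, using \eqref{r1}. We discard errors which are uniformly $o(T^{-1})t^{-1-\alpha}$.

By \eqref{leib} and $L\Lambda Q=-Q$, the first term is
$$\la\e,-g_TQ+g_T'(2Q\psi-(1+\alpha)D^\alpha\psi)\ra .$$
We expand $g_T$ and $g_T'$ at $y_j$. Since $zQ\in L^2$, dominated convergence turns this into
$$-g_T(y_j)p_j+g_T'(y_j)\bigl(m'p_j+\la\e,V\ra\bigr),\qquad V=(2\psi-m'-z)Q-(1+\alpha)D^\alpha\psi .$$
The function $V$ is odd and square integrable. By parity, the second term of \eqref{dz} is
$$\tfrac12v_j\bigl(M'(c_j)g_T(y_j)-m_jm'g_T'(y_j)\bigr).$$
For the third, note that $R_k\Lambda Q=O(t^{-1-\alpha})$ in $L^1\cap L^2$. Near $y_k$, the function $\psi$ tends to $0$ if $j=1$ and to $m'$ if $j=2$. So this term is negligible if $j=1$, and it is $m'g_T'(y_1)q_1$ if $j=2$. The fourth term is negligible. Indeed, $\la\e^2,\p\zeta\ra=O(t^{-2-2\alpha})$ and $\la F,g_T'\psi\ra=O(T^{-1/2}t^{-2-\alpha})$. Moreover, \eqref{F} and the oddness of $zQ\Lambda Q$ give $\la F,g_T\Lambda Q\ra=O(T^{-1}t^{-2-\alpha}+t^{-5/2-\alpha})$.

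We integrate \eqref{dz} over $[dT,\infty)$ and remove $V$ by Lemma~\ref{odd}. Since $\frac12M'(c_j)v_j-p_j=\frac\beta2(2\tau p_j-q_j)$ and $m'=\beta\ell_j$, we arrive at
\begin{equation}\label{qrel}
\begin{split}
\int q_jg_T(y_j)\,dt={}&2\tau\int p_jg_T(y_j)\,dt+\ell_j\int q_jg_T'(y_j)\,dt\\
&+2\ell_2\mathbf 1_{j=2}\int q_1g_T'(y_1)\,dt+o(T^{-1-\alpha}).
\end{split}
\end{equation}
Now $c_j(y_2-y_1)=y_j-\bar x+O(t^{-\alpha})$. Hence \eqref{r2} and \eqref{Qx} give
\begin{equation}\label{pexp}
2\tau p_j=\dot y_j\bigl(A_jy_j^{-1-\alpha}+A_j'y_j^{-1-2\alpha}+(1+\alpha)A_j\bar x\,y_j^{-2-\alpha}\bigr)+o(t^{-2-\alpha}).
\end{equation}
The integrals containing $g_T'$ in \eqref{qrel} are $O(T^{-1-\alpha})$. Thus, for every $g$,
$$\int q_jg_T(y_j)\,dt=A_j\int_0^\infty x^{-1-\alpha}g_T\,dx+o(T^{-\alpha}).$$
Applied to $g'$, this reads
$$\int q_jg_T'(y_j)\,dt=(1+\alpha)A_j\int_0^\infty x^{-2-\alpha}g_T\,dx+o(T^{-1-\alpha}).$$
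Substituting this and \eqref{pexp} in \eqref{qrel} completes the proof.
\end{proof}

The next lemma removes the restriction on the support of the test function.

\begin{lemma}\label{sum}
Let $0<e<n$ and $f\in L^1(t_0,\infty)$, and let $\sigma$ be a linear combination of powers $x^{-1-s}$ with $0<s<n$. Assume that, for every $g\in C_c^\infty(0,\infty)$,
$$\mathcal R_T(g)\equiv\int fg_T(y_j)\,dt-\int_0^\infty\sigma g_T\,dx=o(T^{-e}).$$
If $|(z\p_z)^iG_X(z)|\le C_i\min\{1,z^n\}$ for all $i\ge0$, $z>0$ and $X\ge1$, then $\mathcal R_X(G_X)=o(X^{-e})$ as $X\to\infty$.
\end{lemma}

\begin{proof}
By the Banach--Steinhaus theorem, the hypothesis holds uniformly on bounded subsets of $C_c^\infty(0,\infty)$. Split $G_X(x/X)$ by a dyadic partition of unity. The part $x\le C$ contributes $O(X^{-n})$. The part $x\sim T=2^l$ contributes $o(T^{-e})\min\{1,T/X\}^n$. The sum over $l\ge0$ is $o(X^{-e})$.
\end{proof}

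\begin{proof}[Proof of Theorem \ref{th1}]
Suppose that $u$ is also pure as $t\to+\infty$. By Proposition~\ref{speeds}, we are in the situation of \eqref{glob} and \eqref{wt}. Put
$$\Delta_j=x_j^+-x_j^-=\int_\R(\dot y_j-c_j)\,dt .$$
We have $S\in L^1(\R^2)$ and $\p_t(e^{-it\omega}\widehat\e)=-i\xi e^{-it\omega}\widehat S$. As $\e\to0$ in $L^2$ at both ends, we obtain the Fourier form of \eqref{duh}:
\begin{equation}\label{zero}
\iint S(x,t)e^{-i(\xi x+\omega(\xi)t)}\,dx\,dt=0 .
\end{equation}
This holds for almost every $\xi$, hence for all $\xi$ by continuity. At each time, $\int(2R\e+\e^2+2R_1R_2)\,dx=M[u]-M_1-M_2=0$. So the choice $\xi=0$ gives our first equation,
\begin{equation}\label{E1}
m_1\Delta_1+m_2\Delta_2=0 .
\end{equation}

To expand \eqref{zero} further, we average it over $\xi\sim1/X$, with $X\to\infty$. Since $\alpha\ne1$, there is a real $\rho\in C_c^\infty(1,2)$ such that $\int\rho(\eta)\eta^sd\eta$ equals $0$ for $s=0,2,2+\alpha,2+2\alpha$, and equals $1$ for $s=\alpha,1+\alpha$. Set
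$$\Phi(z,s)=\int\rho(\eta)\cos(\eta z+\eta^{1+\alpha}s)\,d\eta,\qquad\Phi_X(x,t)=\Phi\Bigl(\frac xX,\frac t{X^{1+\alpha}}\Bigr).$$
Then $\iint S\Phi_X=0$. The function $\Phi_X$ is invariant under reflection, so negative times can be treated like positive ones.

The function $\Phi$ has bounded derivatives and vanishes to the fourth order at the origin. With $r=\la t\ra+|x|$, it follows that $|\p^n\Phi_X|\le CX^{-n}\min\{1,r/X\}^{4-n}$ for $n\le2$. Fix $\gamma$ with $1+\alpha<\gamma<1+\alpha+\delta$. Then, for $|x'|\le Cr$,
\begin{equation}\label{Phi}
\begin{gathered}
|\Phi_X|+r|\p\Phi_X|\le CX^{-\gamma}r^\gamma,\\
|\p\Phi_X(x,t)-\p\Phi_X(x',t)|\le CX^{-\gamma}r^{\gamma-1-\delta}|x-x'|^\delta .
\end{gathered}
\end{equation}

Let $\boldsymbol\delta_j$ be the Dirac mass at $y_j(t)$. Put $N_j=R_j-m_j\boldsymbol\delta_j$ and $N_{12}=R_1R_2-\sum_jm_jh_j\boldsymbol\delta_j$. Then \eqref{S} becomes
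$$S=\sum_jq_j\boldsymbol\delta_j-\sum_j(\dot y_j-c_j)N_j+2N_{12}+2\sum_j(R_j\e-p_j\boldsymbol\delta_j)+\e^2 .$$
Denote by $J_1,\dots,J_5$ the space-time integrals of these five terms against $\Phi_X$, so that $J_1+\dots+J_5=0$. We write $f\simeq g$ if $f-g$ is a linear combination of $X^{-2\alpha}$ and $X^{-2}$, up to $o(X^{-1-\alpha})$. We will repeatedly use that $3\alpha>1+\alpha$.

\smallskip
{\it The term $J_1$.} The times $|t|\le t_0$ contribute $O(X^{-4})$. For $t\ge t_0$ we have $t=y_j/c_j+O(1)$, whence
$$\Phi_X(y_j,t)=G_X(y_j/X)+O\bigl(X^{-1-\alpha}\min\{1,t/X\}\bigr),\qquad G_X(z)=\Phi(z,X^{-\alpha}z/c_j).$$
The error contributes $o(X^{-1-\alpha})$, because $q_j$ is integrable. The functions $G_X$ are bounded in the Schwartz class, depend smoothly on $X^{-\alpha}$, and vanish to the fourth order at $0$. For $0<s<4$ we therefore have
$$\int_0^\infty x^{-1-s}G_X(x/X)\,dx=X^{-s}\bigl(\Gamma_s+CX^{-\alpha}+O(X^{-2\alpha})\bigr),$$
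with $\Gamma_s=\int_0^\infty z^{-1-s}\Phi(z,0)\,dz$. For $s=\alpha$ and $s=1+\alpha$, the Mellin transform of the cosine gives $\Gamma_s=\Gamma(-s)\cos(\pi s/2)$. Thus $\Gamma_\alpha=-1/(2\kappa)$ and $\Gamma_{1+\alpha}\ne0$.

We now apply Lemmas~\ref{source} and~\ref{sum}, with $n=4$ and $e=1+\alpha$, to $u$ and to its reflection. The corresponding values of $x_j$ are $x_j^+$ and $-x_j^-$. With
$$A=A_1+A_2,\qquad Z=A_1\ell_1+A_2\ell_2+2A_1\ell_2,$$
we obtain
\begin{equation}\label{J1}
J_1\simeq-\frac A\kappa X^{-\alpha}+(1+\alpha)\Gamma_{1+\alpha}\bigl[A(c_2\Delta_1-c_1\Delta_2)+2Z\bigr]X^{-1-\alpha}.
\end{equation}

{\it The term $J_2$.} With $\xi=\eta/X$, we have
$$J_2=-\sum_j\int\rho(\eta)\bigl(\widehat Q_{c_j}(\xi)-m_j\bigr)\bigl(\Delta_j+U_j(\xi)\bigr)\,d\eta,$$
where
$$U_j(\xi)=\int_\R(\dot y_j-c_j)\bigl[\cos(\xi y_j+\omega(\xi)t)-1\bigr]\,dt=O(\xi^\alpha)$$
by \eqref{glob}. In view of \eqref{Qxi}, the contribution of $U_j$ is $CX^{-\alpha}\int\rho\,\eta^\alpha U_j\,d\eta+o(X^{-1-\alpha})$. We claim that
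\begin{equation}\label{U}
\int\rho(\eta)\eta^\alpha U_j(\eta/X)\,d\eta=CX^{-\alpha}+o(X^{-1}).
\end{equation}
The times $|t|\le t_0$ contribute $O(X^{-2})$, and replacing $t$ by $y_j/c_j$ in the cosine costs $O(X^{-1-\alpha})$. By \eqref{Qx}, \eqref{r2} and Lemma~\ref{source}, the function $\dot y_j-c_j=2h_j+(2p_j-q_j)/m_j$ satisfies the hypothesis of Lemma~\ref{sum} with $\sigma=Cx^{-1-\alpha}$, $e=1$ and $n=2$. Applying that lemma to
$$G_X(z)=\int\rho(\eta)\eta^\alpha\bigl[\cos(\eta z+X^{-\alpha}\eta^{1+\alpha}z/c_j)-1\bigr]\,d\eta$$
proves \eqref{U}, since $\int_0^\infty z^{-1-\alpha}G_X\,dz=C+O(X^{-\alpha})$. Using \eqref{Qxi} for the part containing $\Delta_j$, we conclude that
\begin{equation}\label{J2}
J_2\simeq X^{-\alpha}\sum_j\frac{m_j}{c_j}\Delta_j .
\end{equation}

{\it The term $J_3$.} Suppose first that $y_j(t)$ is replaced by $c_jt$ in the definition of $N_{12}$. In the variables $x-c_1t$ and $x-c_2t$, the integral of $N_{12}e^{-i(\xi x+\omega t)}$ equals
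$$\bigl(\widehat Q_{c_1}(c_2\xi+\omega)-m_1\bigr)\bigl(\widehat Q_{c_2}(c_1\xi+\omega)-m_2\bigr)-m_1m_2 .$$
By \eqref{Qxi}, this is $-m_1m_2+C\xi^{2\alpha}+o(\xi^{1+\alpha})$ as $\xi\to0^+$. As $\int\rho=0$, its average is $\simeq0$.

To estimate the effect of the replacement, view $H=\la N_{12},\Phi_X(t)\ra$ as a function of $y_1,y_2$, for $y_j=c_jt+O(1)$. For bounded $t$, \eqref{Phi} gives $H=O(X^{-\gamma})$, since $\gamma<1+2\alpha$. For large $|t|$, write $\Phi_X=\Phi^0+\Phi^1+\Phi^2$ using cut-offs at scale $|t|$. Here $\Phi^j$, $j=1,2$, is supported in $|x-c_jt|\le|t|/3$ and equals $\Phi_X$ on $|x-c_jt|\le|t|/4$. The part $\Phi^0$ contributes $O(X^{-\gamma}|t|^{\gamma-2-2\alpha})$ to $\nabla_yH$. The part $\Phi^j$ contributes the derivatives of $\la N_j,R_k\Phi^j\ra$. They have the form $\la N_j,f\ra$, with $f=\p(R_k\Phi^j)$ or $f=-\Phi^j\p R_k$. By \eqref{Phi}, the $\delta$-H\"older seminorm of $f$ is $O(X^{-\gamma}|t|^{\gamma-2-\alpha-\delta})$. The same bound holds for $\la N_j,f\ra=\int R_j(f-f(y_j))$. These bounds are integrable in $t$. Hence the replacement costs $O(X^{-\gamma})$, and $J_3\simeq0$.

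\smallskip
{\it The terms $J_4$ and $J_5$.} In $J_4$ we expand $\Phi_X$ to the first order at $x=y_j$. By \eqref{Phi} and \eqref{wt}, the remainder contributes at most
$$CX^{-\gamma}\bigl\||z|^{1+\delta}Q_{c_j}\bigr\|_2\int_\R\|r^{\gamma-1-\delta}\e\|_2\,dt\le CX^{-\gamma}\int_\R\la t\ra^{\gamma-2-\alpha-\delta}dt\le CX^{-\gamma}.$$
The linear term is $2\int\p\Phi_X(y_j,t)\la\e,(x-y_j)R_j\ra\,dt$. We treat it like $J_1$, with $G_X(z)=(\p_z\Phi)(z,X^{-\alpha}z/c_j)$. Lemma~\ref{odd} for $V=zQ_{c_j}$, and Lemma~\ref{sum} with $\sigma=0$, $e=\alpha$, $n=3$, show that it is $X^{-1}o(X^{-\alpha})$. Thus $J_4\simeq0$. Finally, \eqref{Phi} and \eqref{wt} give
$$|J_5|\le CX^{-\gamma}\int_\R\la t\ra^{\gamma-2-2\alpha}dt\le CX^{-\gamma}.$$

We have shown that the sum of the right hand sides of \eqref{J1} and \eqref{J2} is $\simeq0$. Since $\alpha\ne1$, neither $\alpha$ nor $1+\alpha$ belongs to $\{2\alpha,2\}$. The coefficients of $X^{-\alpha}$ and $X^{-1-\alpha}$ must therefore vanish:
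\begin{gather}
\frac{m_1}{c_1}\Delta_1+\frac{m_2}{c_2}\Delta_2=\frac A\kappa,\label{E2}\\
A(c_2\Delta_1-c_1\Delta_2)+2Z=0.\label{E3}
\end{gather}
Put $W=c_2^{2+\alpha}-c_1^{2+\alpha}$, so that $A=A_0W$. Recalling that $c_2-c_1=1$, we solve \eqref{E1} and \eqref{E2}:
\begin{equation}\label{shift}
\Delta_1=-2\tau m_2W,\qquad\Delta_2=2\tau m_1W .
\end{equation}
We insert these values in \eqref{E3} and divide by $2\tau A_0$, which is not zero. This yields
$$W^2(M_1+M_2)=c_2^\alpha M_2-c_1^\alpha M_1-2c_1^{2+\alpha}\frac{m_2}{c_2}.$$
But $W>c_2^{1+\alpha}(c_2-c_1)=c_2^{1+\alpha}$ and $c_2>1$. So the left hand side is larger than $c_2^\alpha M_2$, while the right hand side is smaller. This contradiction proves the theorem.
\end{proof}

\begin{remark}
The constant $\tau$ measures how the integral $m(c)$ of a solitary wave depends on its speed. If $\tau\ne0$, a wave whose speed is slowly changed by the tail of the other one has to exchange part of its integral with a long, low shelf. Such shelves are familiar from formal perturbation theory \cite{KN}, and Lemma~\ref{source} can be read as a computation of their profile. For $\alpha=1$ we have $\tau=0$. The system \eqref{E1}, \eqref{E2}, \eqref{E3} is then compatible, and \eqref{shift} reduces to $\Delta_1=\Delta_2=0$. This agrees with the absence of shifts in the Benjamin--Ono multi-solitons \cite{Mat}.
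\end{remark}

\begin{remark}
Our argument gives no lower bound on the amount of radiation. It also leaves open the case of three or more incoming waves, where there are more unknown shifts and further terms of the far field would be needed.
\end{remark}

\end{document}
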